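\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{corr}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Lie groups of power series and the field of norms]{$p$-adic Lie groups of power series\\ and the field of norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

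\begin{abstract}
We consider groups of automorphisms of the field $k((t))$, where $k$ is finite of characteristic~$p$. We prove that an infinite compact $p$-adic Lie group of such automorphisms is the Galois group of an extension of a local field, acting on its field of norms, if and only if it is arithmetically profinite. This extends a theorem of Wintenberger from abelian groups to arbitrary $p$-adic Lie groups, including the semisimple ones. We also determine all closed subgroups of the Nottingham group that arise from a base field of characteristic~$p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a finite field of characteristic $p$, and let $X=k((t))$, with valuation $v$ and ring of integers $\cO=k[[t]]$. An element $g$ of the group $\cA$ of $k$-automorphisms of $X$ is determined by the power series $gt$, and its \emph{ramification number} is
\[ i(g)\coloneqq v(gt-t)-1 .\]
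The elements with $i(g)\ge1$ form the \emph{Nottingham group} $\cN$. For a closed subgroup $G$ of $\cA$, with Haar probability measure $dg$, and for real numbers $l,x\ge0$, put
\[ G[l]\coloneqq\{g\in G: i(g)\ge l\},\qquad
\varphi_G(x)\coloneqq\int_0^x\frac{dl}{[G:G[l]]}=\int_G\min\{i(g),x\}\,dg .\]
The group $G$ is \emph{arithmetically profinite} (APF) if $\varphi_G$ is unbounded, \emph{i.e.}, if $\int_G i(g)\,dg=\infty$.

Such groups occur in Galois theory. By a local field we mean a finite extension of $\Q_p$ or of $\F_p((t))$. To an infinite, totally ramified, APF Galois extension $L$ of a local field $K$, Fontaine and Wintenberger attach the \emph{field of norms} $X_K(L)$. It is a local field of characteristic $p$, on which $\Gal(L/K)$ acts as an APF group \cite{Win83}. By a theorem of Sen \cite{Sen72}, the construction applies to all infinite totally ramified $p$-adic Lie extensions of $p$-adic fields. We say that $G$ \emph{comes from} $L/K$ if some isomorphism of valued fields $X\cong X_K(L)$ carries $G$ onto $\Gal(L/K)$, and that $G$ is \emph{of Galois type} if it comes from some such extension.

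The problem of deciding which groups are of Galois type has its roots in the analogy between automorphism groups and Galois groups studied by Sen \cite{Sen69} and Fontaine \cite{Fon71}. Wintenberger proved that infinite abelian $p$-adic Lie groups are of Galois type \cite{Win80,Win04}, and Keating extended this to all infinite closed abelian subgroups of $\cA$ \cite{Kea09}. These theorems are basic tools in non-archimedean dynamics, see \emph{e.g.} \cite{LMS02,HL15}. Non-abelian Lie groups were studied by Wintenberger \cite{Win79} and Laubie \cite{Lau88}, see also \cite[\S\S2--4]{Fes99}. To our knowledge, the realization results available for them require either that $G$ is solvable, or that its ramification grows so fast that the base field has characteristic~$p$. We claim no novelty in these two cases. The main difficulty is to produce a field of characteristic zero from a group such as $\mathrm{SL}_2(\Z_p)$, whose open subgroups have no infinite abelian quotient. In this paper we solve the problem for all $p$-adic Lie groups.

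\section{Main results}

Our first result concerns Lie groups. The second, which enters the proof of the first, concerns arbitrary closed subgroups of $\cN$.

\subsection{Lie groups}

\begin{thm}\label{thm:lie}
Let $G$ be an infinite closed subgroup of $\cA$ that is a $p$-adic Lie group. Then the following are equivalent.
\begin{enumerate}
\item $G$ is of Galois type.
\item $G$ is arithmetically profinite.
\item $\liminf_{l\to\infty} l/[G:G[l]]>0$.
\end{enumerate}
\end{thm}

The implication (1)$\Rightarrow$(3) is due to Sen and Wintenberger, see \cite[1.2.2]{Win83}, and (3)$\Rightarrow$(2) is clear. We prove (2)$\Rightarrow$(1) in \S\ref{sec:proof}.

\begin{rem}\label{rem:formal}
In contrast with the abelian case, condition (2) is not automatic. Let $G$ be the automorphism group of the Honda formal group of height $h\ge2$ over $\F_{p^h}$. It is a Lie group of dimension $h^2$. Its ramification numbers are the integers $p^j-1$, and the elements with $i(g)=p^j-1$ form a set of measure at most $p^{-h(j-1)}$. Hence $\int_G i(g)\,dg<\infty$.
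\end{rem}

\subsection{Base fields of positive characteristic}

Denote by $F$ the completion of $\bigcup_m X^{1/p^m}$. The valuation $v$ and the action of $\cA$ extend to $F$.

\begin{thm}\label{thm:charp}
An infinite closed subgroup $G$ of $\cN$ comes from an extension of a local field of characteristic $p$ if and only if $F^G\ne k$.
\end{thm}

No hypothesis is made here on the structure of $G$ or on its ramification. To state a consequence, put
\[ \kappa(G)\coloneqq\limsup_{l\to\infty}\frac{l}{[G:G[l]]} .\]

\begin{corr}\label{c:nonfg}
If a closed subgroup $G$ of $\cN$ satisfies $\kappa(G)>0$ and is not topologically finitely generated, then it is of Galois type.
\end{corr}

We do not know whether every infinite APF subgroup of $\cA$ is of Galois type, and we do not treat infinite residue fields.

\subsection{Organization of the paper}

Two applications are stated in \S\ref{sec:apps}, and \S\ref{sec:norms} collects what we need about fields of norms. In \S\ref{sec:approx} we study elements of $X$ that are nearly invariant under a group, and prove Theorem~\ref{thm:charp}. In \S\ref{sec:abelian} we treat Lie groups with $\kappa(G)>0$. There we use Iwasawa theory to enlarge an open subgroup $H$ to a product $H\times A$ with $A$ infinite and abelian. We then apply Theorem~\ref{thm:charp} to $H$, and the abelian theory to $A$. In \S\ref{sec:simple} we show that an APF group with simple Lie algebra satisfies $\kappa(G)>0$. The proofs are completed in \S\ref{sec:proof}.

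\section{Applications}\label{sec:apps}

For $g$ in $\cN$, the integers $i_n(g)\coloneqq i(g^{p^n})$ are the \emph{lower ramification numbers} of $g$. In a group with simple Lie algebra, those of a single element decide whether the group is of Galois type. Throughout, simple Lie algebras are non-abelian.

\begin{corr}\label{c:simple}
Let $G$ be a closed $p$-adic Lie subgroup of $\cN$ whose Lie algebra is simple of dimension $d$, and let $g\in G$ have infinite order. Then $G$ is of Galois type if and only if $\sum_n i_n(g)p^{-dn}=\infty$. In that case $\inf_n i_n(h)p^{-dn}>0$ for every $h\in G$ of infinite order.
\end{corr}

The next statement is a non-abelian form of Sen's congruences \cite{Sen69}.

\begin{corr}\label{c:swan}
Let $G$ be an infinite APF $p$-adic Lie subgroup of $\cA$, and let $\chi$ be the character of a continuous finite-dimensional complex representation of $G$. Then $\int_G i(g)(\chi(1)-\chi(g))\,dg$ is an integer.
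\end{corr}

\section{The field of norms}\label{sec:norms}

We first list the known results that we use, and then prove three lemmas. Let $L/K$ be an infinite, totally ramified, APF Galois extension with group $G$. The field $X_K(L)$ consists of the norm-compatible families in the finite subextensions, so it does not change if $K$ is replaced by one of these. The automorphisms of $L$ that preserve $K$ act faithfully on it. We write $G_K$ for the absolute Galois group of $K$.

\begin{itemize}
\item[(N1)] The upper ramification group $G^{\varphi_G(l)}$ equals $G[l]$ \cite[3.3]{Win83}. Suppose that $G$ is pro-$p$, let $l_0<l_1<\cdots$ be the values of $i$ on $G\setminus\{1\}$, and put $K_n\coloneqq L^{G[l_n]}$ and $q_n\coloneqq[K_n:K]$. Then $g\notin G[l_n]$ has ramification number $i(g)$ on $K_n$. Taking the component $\alpha_n$ of $\alpha$ in $K_n$ gives a ring isomorphism $\cO_{X_K(L)}/\fm^{r}\cong\cO_{K_n}/\fm^{r}$ for $r=\lceil l_n/2\rceil$ \cite[2.2.1, 2.3.1]{Win83}.
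\item[(N2)] There is an equivalence $L'\mapsto X_{L/K}(L')$, preserving residue fields, from the separable algebraic extensions of $L$ to those of $X_K(L)$. It identifies $G_K$ with the group of all automorphisms of $X_K(L)^{\sep}$ that extend an element of $G$ \cite[3.2.2--3.2.4]{Win83}.
\item[(N3)] If $L'/L$ is infinite, then $L'/K$ is APF if and only if $X_{L/K}(L')/X_K(L)$ is. In that case the two extensions have canonically the same field of norms \cite[3.4.1]{Win83}.
\item[(N4)] If $K$ is $p$-adic and $G$ is a Lie group, then $X_K(L)^{\sep}$ is canonically a dense subfield of the tilt $C^\flat$ of the completed algebraic closure $C$ of $K$ \cite[4.2, 4.3]{Win83}.
\item[(N5)] Every infinite closed abelian subgroup of $\cA$ is of Galois type. Given two infinite totally ramified abelian extensions, every isomorphism of their fields of norms that matches the Galois groups is induced by a unique isomorphism of the extensions \cite{Win80}, \cite[Theorem 1.1]{Kea09}.
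\end{itemize}

The first lemma is a form of Herbrand's theorem.

\begin{lemma}\label{l:herbrand}
Suppose that $N\subset\cN$ comes from an extension $Y_\infty/Y$ of characteristic $p$. Let $G\supset N$ be a closed subgroup of $\cN$ induced by automorphisms of $Y_\infty$ that preserve $Y$. Then $Q\coloneqq G/N$ is a closed subgroup of the Nottingham group of $Y$, and
\[ [G:G[l]]=[N:N[l]]\cdot[Q:Q[\varphi_N(l)]],\qquad \varphi_G=\varphi_Q\circ\varphi_N .\]
\end{lemma}

\begin{proof}
The kernel of the action of $G$ on $Y$ is $N$. Let $\sigma\in G\setminus N$, and let $Y_n$ be the fields in (N1), which $\sigma$ preserves. The argument of \cite[IV, Proposition 3 and Lemma 4]{Ser79} does not need $\sigma$ to have finite order, and gives $i_Y(\sigma)=\varphi_{Y_n/Y}(\max_{\tau\in N}i_{Y_n}(\sigma\tau))$. By (N1), for large $n$ this equals $\varphi_N(\max_{\tau\in N}i(\sigma\tau))$. Hence $G[l]$ maps onto $Q[\varphi_N(l)]$. Since $\varphi_N$ is unbounded, the action on $Y$ is continuous, and the lemma follows.
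\end{proof}

The second is a variant of \cite[\S4]{Win83} that does not require the extension to be strictly APF.

\begin{lemma}\label{l:iota}
In the notation of \textup{(N1)}, suppose that $G$ is pro-$p$ and $K$ has characteristic $p$. Let $\widetilde L$ be the completed perfection of $L$, with $v(K^\times)=\Z$. Then $\iota(\alpha)\coloneqq\lim_n\alpha_n^{q_n}$ defines an embedding of valued fields $X_K(L)\to\widetilde L$, and $K$ lies in the completed perfection of its image.
\end{lemma}

\begin{proof}
Put $s_n\coloneqq l_n/|k|$, and let $\alpha$ be integral. The element $\alpha_n$ is the product of $q_{n+1}/q_n\le|k|$ conjugates of $\alpha_{n+1}$, each congruent to $\alpha_{n+1}$ modulo $\fm_{K_{n+1}}^{l_n}$. Thus $v(\alpha_n^{q_n}-\alpha_{n+1}^{q_{n+1}})\ge s_n$. So the limit exists, and $v(\iota(\alpha)-\alpha_n^{q_n})\ge s_n$. The map $\iota$ is multiplicative and preserves valuations, and it is additive by (N1).

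Let $\varpi$ be a uniformizer of $X_K(L)$, and write $\varpi_0=f_n(\varpi_n)$ with $f_n\in k[[T]]$. The series $f_n(T)-\varpi_0$ is divisible in $\cO_{K_n}[[T]]$ by $\prod_{g\in G/G[l_n]}(T-g\varpi_n)$. At $T=\iota(\varpi)^{1/q_n}$, the factor indexed by $g$ has valuation at least $\min\{i(g),s_n\}/q_n$. Hence
\[ v\bigl(f_n(\iota(\varpi)^{1/q_n})-\varpi_0\bigr)\ge\varphi_G(s_n)\longrightarrow\infty.\qedhere\]
\end{proof}

The third is part of Wintenberger's full faithfulness theorem \cite{Win80}. We include a short proof.

\begin{lemma}\label{l:normalizer}
Suppose that a $p$-adic Lie group $N\subset\cN$ comes from an extension $L/K$ of characteristic zero. Then every $g\in\cA$ normalizing $N$ is induced by an automorphism of $L$ preserving $K$.
\end{lemma}

\begin{proof}
Extend $g$ to $X^{\sep}$, and then by (N4) to an isometry of $C^\flat$. By (N2), conjugation by $g$ is a topological automorphism of $G_K$ preserving $G_L$. It preserves the cyclotomic character $\chi$, since $\mu_{p^\infty}$ is the dualizing module of $G_K$ at $p$.

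Let $\eta=(1,\zeta_p,\zeta_{p^2},\dots)\in C^\flat$, and write $g\eta=(y_0,y_1,\dots)$. Every $\gamma\in G_K$ raises $g\eta$ to the power $\chi(\gamma)$, so it multiplies $\log y_0$ by $\chi(\gamma)$. By Tate's theorem \cite[\S3.3]{Tat67}, $\log y_0=0$. Therefore $g\eta=\eta^a$ with $a\in\Q_p$, and $a\in\Z_p^\times$ because $v(g\eta-1)=v(\eta-1)$.

For each $a\in\Z_p^\times$, the element $\sum_{j=0}^{p-1}[\eta^{aj/p}]$ generates the kernel of Fontaine's map $W(\cO_{C^\flat})\to\cO_C$. So $g$ preserves this kernel, and is the tilt of a continuous automorphism of $C$. This automorphism normalizes $G_K$ and $G_L$, so it preserves $K$ and $L$ by the Ax--Sen--Tate theorem. It induces $g$ on $X$ by (N4).
\end{proof}

\section{Approximate invariants}\label{sec:approx}

An infinite group fixes no nonconstant element of $X$. In the first part of this section we describe the elements that it nearly fixes, and in the second part we prove Theorem~\ref{thm:charp}. For procyclic groups, partial norms of $t$ are used for similar purposes in \cite{Sen69} and \cite{Win04}. We work instead with best possible approximations.

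\subsection{Expansions}

Let $H$ be an infinite closed subgroup of $\cN$. For $a\in X^\times$ and $m\ge0$ put
\[ w(a)\coloneqq\min_{h\in H}v(ha/a-1),\qquad \rho_m\coloneqq\sup\{w(a):v(a)=p^m\},\qquad \eps_m\coloneqq\rho_m/p^m,\]
and put $\rho_{-1}\coloneqq0$. We add $H$ to the notation when necessary. Each $\rho_m$ is finite. Otherwise, by compactness, $H$ would fix an element $a$ of valuation $p^m$, whereas $X/k((a))$ is a finite extension. We have $\rho_0=\min_{h\in H}i(h)$. Since $w(a^p)=pw(a)$, the sequence $\eps_m$ is nondecreasing, and we denote its limit by $\eps(H)\le\infty$. In particular $\rho_m-\rho_{m-1}\ge\rho_m/2$.

If $H'$ is an open subgroup of $H$ of index $p^r$, then taking products over coset representatives shows that
\begin{equation}\label{eq:norm}
\rho_{m+r}(H)\ge\rho_m(H'),\qquad\text{and so}\qquad \eps_r(H)\ge\frac{\min_{h\in H'}i(h)}{[H:H']} .
\end{equation}
For $m\ge1$, the valuations of the elements with $w(a)>\rho_{m-1}$ form a subgroup of $\Z$ that contains $p^m$ but not $p^{m-1}$. Hence
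\begin{equation}\label{eq:div}
w(a)>\rho_{m-1}\quad\Longrightarrow\quad p^m\mid v(a).
\end{equation}
In what follows $x_m$ denotes an element with $v(x_m)=p^m$ and $w(x_m)=\rho_m$.

\begin{lemma}\label{l:expansion}
Let $a\in\cO$ be nonzero, and put $\nu\coloneqq v(a)+\min\{w(a),\rho_m\}$. Then $a$ is congruent modulo $t^\nu$ to a $k$-linear combination of monomials $x_r^j$ with
\[ 0\le r\le m,\qquad jp^r\ge v(a),\qquad \nu-\rho_r\le jp^r<\nu-\rho_{r-1}.\]
In particular, if $w(a)\ge\rho_m$, then $v(a-f(x_m))\ge v(a)+\rho_m/2$ for some polynomial $f$ over $k$.
\end{lemma}

\begin{proof}
Both $a$ and the listed monomials are $H$-invariant modulo $t^\nu$. Suppose that after subtracting a combination of them we are left with an element $a'$ of valuation $s$, where $v(a)\le s<\nu$. Define $r\le m$ by $\rho_{r-1}<\nu-s\le\rho_r$. Since $w(a')\ge\nu-s$, we have $p^r\mid s$ by \eqref{eq:div}. So we can raise the valuation by subtracting a multiple of $x_r^{s/p^r}$, and the first assertion follows by induction. For the second, note that the monomials with $r<m$ have valuation at least $\nu-\rho_{m-1}$.
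\end{proof}

\begin{lemma}\label{l:choice}
We can choose the $x_m$ so that $x_0=t$ and
\begin{enumerate}
\item $v(x_m-x_{m-1}^p)\ge p^m(1+\eps_{m-1}/2)$ for $m\ge1$;
\item $v(gx_m-x_m)=p^m(1+i(g))$ for $m\ge0$ and every $g\in\cN$ with $i(g)<\rho_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $x_0,\dots,x_{m-1}$ have been chosen, and let $x$ be a provisional choice of $x_m$. Apply Lemma~\ref{l:expansion} to $a=x_{m-1}^p$, so that $\nu=p^m(1+\eps_{m-1})$. We obtain
\begin{equation}\label{eq:xm}
x_{m-1}^p\equiv f(x)+y \pmod{t^\nu},
\end{equation}
where $f$ is a polynomial and $y$ is a combination of monomials $x_r^j$ with $r<m$ and
\[ jp^r\ge\nu-\rho_r\ge p^m+(p^m-p^r)\eps_{m-1}.\]
Put $x_m\coloneqq f(x)$. Then (1) holds, so $v(x_m)=p^m$. Also $w(x_m)=\rho_m$, because $hx-x$ divides $hx_m-x_m$.

Now let $l\coloneqq i(g)<\rho_0\le\eps_{m-1}$. By (2) for $r$, each monomial occurring in $y$ satisfies $v(gx_r^j-x_r^j)\ge jp^r+p^rl>p^m(1+l)$. Moreover $\nu>p^m(1+l)$, while $gx_{m-1}^p-x_{m-1}^p$ has valuation exactly $p^m(1+l)$. Applying $g-1$ to \eqref{eq:xm} gives (2).
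\end{proof}

We fix such a choice from now on. The next lemma will be used in \S\ref{sec:simple}. For a real number $E>0$, the function $\min\{i,E\}$ is well defined on $\cN/\cN[E]$.

\begin{lemma}\label{l:transfer}
Suppose that $0<E\le\eps_m/2$ for some $m$. Then there is a homomorphism $g\mapsto\bar g$ from the normalizer of $H$ in $\cN$ to $\cN/\cN[E]$ that is trivial on $H$ and satisfies $\min\{i(\bar g),E\}=\min\{i(g),E\}$ whenever $i(g)<\rho_0$.
\end{lemma}

\begin{proof}
Let $R$ be the image of $k[x_m]$ in the quotient of $\cO$ by the elements of valuation at least $p^m(1+E)$. Then $R\cong k[z]/(z^{1+\lceil E\rceil})$, and its automorphisms tangent to the identity form the group $\cN/\cN[E]$. If $g$ normalizes $H$, then $w(gx_m)=\rho_m$, so $g$ preserves $R$ by Lemma~\ref{l:expansion}. The group $H$ acts trivially on $R$, and the last assertion follows from Lemma~\ref{l:choice}(2).
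\end{proof}

\subsection{Proof of Theorem \ref{thm:charp}}

We prove the following more precise statement.

\begin{prop}\label{p:charp}
For an infinite closed subgroup $G$ of $\cN$, the following are equivalent:
\begin{enumerate}
\item[(a)] $G$ comes from an extension $L/K$ of characteristic $p$;
\item[(b)] $F^G\ne k$;
\item[(c)] $\eps(G)=\infty$.
\end{enumerate}
If they hold, then $L/K$ can be chosen so that every element of $\cA$ normalizing $G$ is induced by an automorphism of $L$ preserving $K$.
\end{prop}

\begin{proof}
Lemma~\ref{l:iota} shows that (a) implies (b). Assume (b). Then $G$ fixes an element $y$ with $v(y)=up^j$, where $u$ is a positive integer prime to $p$ and $j\in\Z$. Given $R>0$, there are $m$ and $a\in X$ with $v(a^{1/p^m}-y)\ge v(y)+R$. Then $v(a)=up^{m+j}$, so $Rp^m\le w(a)\le\rho_{m+j}$ by \eqref{eq:div}. Thus $\eps(G)\ge Rp^{-j}$, which proves (c).

Assume (c). We first check that $G$ is APF. By Weierstrass preparation, $x_m(T)-x_m(t)$ is a unit of $\cO[[T]]$ times a product of $p^m$ factors $T-z$, with $z$ algebraic over $X$. Given $z$, choose $g_0\in G$ maximizing $v(g_0t-z)$. Then $v(gt-z)\le1+i(g_0^{-1}g)$ for all $g\in G$. Setting $T=gt$ and integrating, we get $p^m+\rho_m\le p^m(1+\int_Gi(g)\,dg)$. So the integral is infinite.

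Every open subgroup $H$ of $G$ has $\eps(H)=\infty$. By Lemma~\ref{l:choice}(1), the limit
\[ \pi_H\coloneqq\lim_{m\to\infty}x_m(H)^{1/p^m}\]
exists in $F$, and $v(\pi_H-x_m(H)^{1/p^m})\ge1+\eps_m(H)/2$. It has the following properties.
\begin{enumerate}
\item[(i)] $\pi_H$ is fixed by $H$, and $v(\pi_H-t)\ge1+\rho_0(H)/2$.
\item[(ii)] If $g\in\cN$ and $i(g)<\rho_0(H)$, then $v(g\pi_H-\pi_H)=1+i(g)$.
\item[(iii)] If $g\in\cA$ normalizes $H$, then $g\pi_H\in k[[\pi_H]]$.
\item[(iv)] If $H'$ is open of index $p^r$ in $H$, then $\pi_H^{p^r}\in k[[\pi_{H'}]]$.
\end{enumerate}
The first is clear, and the second follows from Lemma~\ref{l:choice}(2). For (iii), apply Lemma~\ref{l:expansion} to $gx_m(H)$ and take $p^m$th roots. This shows that $g\pi_H$ differs from an element of the closed ring $k[[\pi_H]]$ by an element of valuation at least $\eps_m(H)/2$, for every $m$. For (iv), argue in the same way with the group $H'$ and the element $a=x_{m+r}(H)$, which satisfies $w_{H'}(a)\ge\rho_m(H')$ by \eqref{eq:norm}.

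Let $l_0<l_1<\cdots$ be the values of $i$ on $G\setminus\{1\}$, and put
\[ q_n\coloneqq[G:G[l_n]],\qquad K_n\coloneqq k\bigl(\bigl(\pi_{G[l_n]}^{1/q_n}\bigr)\bigr)\subset F,\qquad K\coloneqq K_0,\qquad L\coloneqq\bigcup_nK_n .\]
By (i) and (iv), the $K_n$ form a totally ramified tower with $[K_n:K]=q_n$. By (i)--(iii), the group $G/G[l_n]$ acts faithfully on $K_n$ and fixes $K$, and $g\notin G[l_n]$ has ramification number $i(g)$ on $K_n$. Hence $L/K$ is Galois with group $G$, and $G^{\varphi_G(l)}=G[l]$. As $\varphi_G$ is unbounded, $L/K$ is APF.

Lemma~\ref{l:iota} now gives an embedding $\iota\colon X_K(L)\to F$. If $\varpi$ is a uniformizer of $X_K(L)$, then $\iota(\varpi)$ is the limit of the elements $\varpi_n^{q_n}\in k[[\pi_{G[l_n]}]]$. By (i) it lies in $\cO$, and since it has valuation $1$, the image of $\iota$ is $X$. Finally, by (iii) the normalizer of $G$ in $\cA$ preserves each $K_n$, and $\iota$ commutes with its action. This proves (a) and the last assertion.
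\end{proof}

\section{Reduction to abelian groups}\label{sec:abelian}

We first show how the property of being of Galois type passes between related groups. We then apply this to Lie groups with $\kappa(G)>0$.

\subsection{Subgroups and quotients}

\begin{lemma}\label{l:open}
If a closed $p$-adic Lie subgroup $G$ of $\cA$ has an open subgroup $H$ of Galois type, then $G$ is of Galois type.
\end{lemma}

\begin{proof}
Open subgroups of $H$ are of Galois type, so we may assume that $H$ is normal in $G$ and contained in $\cN$. By Lemma~\ref{l:normalizer} or Proposition~\ref{p:charp}, $H$ comes from an extension $L/K$ on which $G$ acts. The finite group $G/H$ acts faithfully on $K$, and trivially on its residue field. So $G$ comes from $L/K^{G/H}$.
\end{proof}

\begin{lemma}\label{l:up}
Let $G$ be a closed subgroup of $\cN$, and let $N$ be an infinite closed normal subgroup of infinite index with $\eps(N)=\infty$. Then $G/N$ can be embedded in the Nottingham group of a local field $Y$ of characteristic $p$, with closed image $Q$, so that
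\begin{enumerate}
\item if $G$ is APF, then so is $Q$;
\item if $Q$ is of Galois type, then so is $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{p:charp}, $N$ comes from an extension $Y_\infty/Y$ of characteristic $p$ on which $G$ acts. Lemma~\ref{l:herbrand} gives the embedding and (1).

Suppose that $Q$ comes from $L/K$, and embed $Y_\infty$ in $Y^{\sep}$. By (N2), each element of $G_K$ agrees on $Y$ with an element of $G$. Since $Y_\infty/Y$ is Galois with group $N$, it therefore preserves $Y_\infty$ and acts on it as an element of $G$. Every element of $G$ occurs in this way. Hence $Y_\infty=X_{L/K}(L')$ for a totally ramified Galois extension $L'/K$ with group $G$. By (N3), $G$ comes from $L'/K$.
\end{proof}

\begin{lemma}\label{l:abelian}
Let $G$ be a closed subgroup of $\cN$ with $\kappa(G)>0$. If $G$ has an infinite closed normal subgroup $N$ such that $G/N$ is infinite and abelian, then $G$ is of Galois type.
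\end{lemma}

\begin{proof}
By \eqref{eq:norm}, for every $l$ we have
\[ \eps(N)\ge\frac{l}{[N:N[l]]}=[G:NG[l]]\cdot\frac{l}{[G:G[l]]}.\]
The index $[G:NG[l]]$ tends to infinity, so $\eps(N)=\infty$. Now apply Lemma~\ref{l:up} and (N5).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:nonfg}]
The Frattini quotient of $G$ is a product of two infinite elementary abelian groups, so Lemma~\ref{l:abelian} applies.
\end{proof}

\subsection{An equivariant abelian extension}

The goal of this subsection is the following result.

\begin{prop}\label{p:kappa}
An infinite closed $p$-adic Lie subgroup $G$ of $\cA$ with $\kappa(G)>0$ is of Galois type.
\end{prop}

The hypothesis passes to open subgroups. By Lemma~\ref{l:open} we may thus assume that $G\subset\cN$ is a uniform pro-$p$ group, see \cite{DDMS}. Let $d$ be its dimension, and put $G_n\coloneqq G^{p^n}$, which has index $p^{dn}$. Let $M$ be the pro-$p$ completion of $X^\times$. It has no $p$-torsion, and it is an extension of $\Z_p$ by $U\coloneqq1+t\cO$. We first show that its coinvariants are large. The growth estimate in the proof is that of Harris \cite{Har79}.

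\begin{lemma}\label{l:iwasawa}
Either $M_G$ is not finitely generated over $\Z_p$, or $\rank_{\Z_p}M_{G_n}\to\infty$.
\end{lemma}

\begin{proof}
Put $V\coloneqq M/pM$ and $\Omega\coloneqq\F_p[[G]]$. Suppose that $M_G$ is finitely generated. By Nakayama's lemma, $V$ is then finitely generated over $\Omega$, and each $M_{G_n}$ is finitely generated over $\Z_p$.

For an integer $l\ge1$, the group $G[l]$ acts trivially on $X^\times/(X^\times)^p(1+t^l\cO)$, which has dimension at least $l/2$ over $\F_p$. If $G[l]\subset G_n$, then $V_{G[l]}$ is generated by $\dim V_{G_n}$ elements over $\F_p[G_n/G[l]]$. Hence $\dim V_{G_n}\ge l/(2[G_n:G[l]])$, and letting $l\to\infty$ gives
\begin{equation}\label{eq:h0}
\dim V_{G_n}\ge\tfrac12\kappa(G)\,p^{dn}.
\end{equation}

The ring $\Omega$ is a Noetherian domain. Its graded ring is the polynomial ring in the symbols $T_j$ of the elements $g_j-1$, where $g_1,\dots,g_d$ generate $G$ \cite[7.24, 7.25]{DDMS}. For a nonzero $a\in\Omega$ we therefore have
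\[ \dim(\Omega/\Omega a)_{G_n}\le\dim\F_p[T_1,\dots,T_d]/(\operatorname{gr}a,T_1^{p^n},\dots,T_d^{p^n})=O(p^{(d-1)n}).\]
A finitely generated $\Omega$-module $P$ of rank $r$ contains $\Omega^r$ with torsion quotient, so $\dim P_{G_n}\le rp^{dn}+O(p^{(d-1)n})$. Choose an exact sequence $0\to P\to\Omega^s\to V\to0$. The ranks of $P$ and $V$ add up to $s$, and so
\begin{equation}\label{eq:h1}
\dim H_1(G_n,V)=\dim P_{G_n}+\dim V_{G_n}-sp^{dn}=O(p^{(d-1)n}).
\end{equation}
Since $M$ has no $p$-torsion, $H_1(G_n,V)$ maps onto the kernel of $p$ on $M_{G_n}$. Thus $\rank M_{G_n}\ge\dim V_{G_n}-\dim H_1(G_n,V)$, which tends to infinity by \eqref{eq:h0} and \eqref{eq:h1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:kappa}]
Choose $H=G_n$ so that $M_H$ either is not finitely generated or has rank greater than $\binom d2+d+1$. Let $\Gamma$ be the group of automorphisms of $X^{\sep}$ that extend an element of $H$, with the topology of pointwise convergence for the valuation. Its orbits are compact by continuity of roots, so $\Gamma$ is a profinite extension of $H$ by $G_X$. Local class field theory identifies $H_1(G_X,\Z_p)$ with the $H$-module $M$, and we get an exact sequence
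\[ H_2(H,\Z_p)\to M_H\to H_1(\Gamma,\Z_p)\to H_1(H,\Z_p)\to0 .\]
As $H$ is uniform, it has a presentation with $d$ generators and $\binom d2$ relations \cite[Chapter 4]{DDMS}. So the first term is generated by $\binom d2$ elements, and $H_1(\Gamma,\Z_p)$ is generated by the image of $U$ together with $d+1$ elements. Dividing by the latter, we obtain an infinite abelian pro-$p$ quotient $A$ of $\Gamma$ onto which $U$ maps.

For $u>0$ let $A^u$ be the image of $1+t^{\lceil u\rceil}\cO$. After replacing $A$ by an infinite quotient, we may assume that
\begin{equation}\label{eq:sparse}
[A:A^u]\le p\,[A:A^{u/p}]\qquad\text{for all }u>0 .
\end{equation}
Indeed, if $A$ is finitely generated we take a quotient $\Z_p$, and use that $A^u$ contains the $p$th powers of the elements of $A^{u/p}$. Otherwise $A$ has infinitely many characters of order $p$, so their ramification breaks are unbounded. We choose a sequence of them whose breaks satisfy $m_{j+1}>pm_j$, and divide by the intersection of their kernels. Then $[A:A^u]=p^{\#\{j\,:\,m_j<u\}}$, and \eqref{eq:sparse} holds.

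Let $X_\infty/X$ be the extension defined by $G_X\to A$. It is totally ramified, with upper ramification groups $A^u$, so it is APF. The group $\Gamma$ acts on $X_\infty$ through $H'\coloneqq H\times A$. By (N1), $H'$ is a closed subgroup of the Nottingham group of the field of norms $X'$ of $X_\infty/X$. Given $l>0$, put $l'\coloneqq\varphi_A^{-1}(l)=\int_0^l[A:A^u]\,du$. By \eqref{eq:sparse} and Lemma~\ref{l:herbrand},
\[ l'\ge\frac{l}{2p}\,[A:A^l],\qquad [H':H'[l']]=[A:A^l]\cdot[H:H[l]],\]
where $H[l]$ refers to the action on $X$. Hence $\kappa(H')\ge\kappa(H)/(2p)>0$. By Lemma~\ref{l:abelian} with $N=H\times\{1\}$, the group $H'$ acting on $X'$ comes from an extension $L'/K$.

Let $L$ be the fixed field of $A$ in $L'$. By (N3), the two abelian extensions $X_\infty/X$ and $X_{L/K}(L')/X_K(L)$ both have field of norms $X'$ and group $A$, compatibly with the action of $H'$. By (N5), a unique isomorphism between them induces the identity of $X'$. By uniqueness it commutes with $H'$. It thus restricts to an $H$-equivariant isomorphism $X\cong X_K(L)$. So $H$ is of Galois type, and by Lemma~\ref{l:open} so is $G$.
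\end{proof}

\section{Ramification numbers in groups with simple Lie algebra}\label{sec:simple}

The APF condition alone would allow $l/[G:G[l]]$ to tend slowly to zero. In this section we rule this out for simple Lie algebras. As in \cite{Sen72}, we work in the abelian subquotients $G_n/G_{2n}$.

\begin{prop}\label{p:simple}
Let $G\subset\cN$ be a uniform pro-$p$ group with simple Lie algebra. If $G$ is APF, then $\kappa(G)>0$.
\end{prop}

Three lemmas precede the proof.

\subsection{Difference operators}

For $\sigma\in\cN$, the operator $\sigma-1$ raises valuations by at least $i(\sigma)$, and $(\sigma-1)^p=\sigma^p-1$. Therefore $i(\sigma^p)\ge p\,i(\sigma)$. This is the method of difference operators, see \cite[\S3.2]{RL03} and \cite[\S5.1]{Nor21}. We need a version of the inequality for cosets.

\begin{lemma}\label{l:delta}
Let $E>0$, let $B$ be a subgroup of $\cN/\cN[E]$, and let $\sigma\in\cN/\cN[E]$ normalize $B$, with $\sigma^p\notin B$. Put
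\[ D\coloneqq\sum_{h\in B\setminus\{1\}}i(h),\qquad I(\tau)\coloneqq\sum_{h\in B}i(\tau h)\quad\text{for }\tau\in\{\sigma,\sigma^p\}.\]
If $pI(\sigma)+D\le E$, then $I(\sigma^p)\ge pI(\sigma)$.
\end{lemma}

\begin{proof}
Lift $\sigma$ to $\cN$, and let $h_1,\dots,h_s\in\cN$ be lifts of the elements of $B$. Let $W$ be the space of those $a\in t^s\cO$ such that $v(ha-a)\ge s+E$ for all $h$ in the preimage of $B$. It is stable under $\sigma$, and it contains $x\coloneqq\prod_jh_jt$.

Put $z_j\coloneqq h_jt/t$ and $P(Z)\coloneqq\prod_j(Z-z_j)$. For a nonzero $a\in W$, division by $P$ in the ring $\cO\langle Z\rangle$ of restricted power series gives
\[ a(tZ)-a(t)=t^{v(a)}Q(Z)P(Z)+R(Z),\qquad Q\in\cO\langle Z\rangle,\quad \deg R<s .\]
We have $v(R(z_j))\ge s+E$ and $v(P'(z_j))=D$. By Lagrange interpolation, the coefficients of $R$ have valuation at least $s+E-D$. Since $v(P(\tau t/t))=I(\tau)$, setting $Z=\tau t/t$ yields
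\begin{equation}\label{eq:gain}
v(\tau a-a)\ge\min\{v(a)+I(\tau),\,s+E-D\}.
\end{equation}
For $a=x$ we have $t^{-s}(x(tZ)-x(t))\equiv Z^s-1 \pmod t$, and so $Q\equiv1\pmod t$. Hence
\begin{equation}\label{eq:exact}
v(\tau x-x)=s+I(\tau)\qquad\text{if }I(\tau)<E-D .
\end{equation}
Put $\Delta_j\coloneqq(\sigma-1)^jx\in W$. By \eqref{eq:gain} and induction, $v(\Delta_j)\ge s+jI(\sigma)$ for $j\le p$. As $\Delta_p=\sigma^px-x$, the inequality $I(\sigma^p)<pI(\sigma)$ would contradict \eqref{eq:exact}.
\end{proof}

\subsection{Proof of Proposition \ref{p:simple}}

Let $G\subset\cN$ be uniform of dimension $d$, with Haar measure $\mu$ and $\Z_p$-Lie algebra $\fg$, and suppose that $\fg\otimes\Q_p$ is simple. Put $G_n\coloneqq G^{p^n}$ as before. By the Campbell--Hausdorff formula, the logarithm induces $G$-equivariant group isomorphisms
\begin{equation}\label{eq:log}
G_n/G_{2n}\cong p^n\fg/p^{2n}\fg .
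\end{equation}
Put $a_n\coloneqq\min_{g\in G_n}i(g)$ and $c_n\coloneqq a_np^{-dn}$. Each element of $G_{n+1}$ is the $p$th power of an element of $G_n$, so $a_{n+1}\ge pa_n$.

\begin{lemma}\label{l:compare}
There is an integer $b\ge1$ such that $a_n\le i(g)\le a_{n+b}$ for all $n\ge0$ and all $g\in G_n\setminus G_{n+1}$. Consequently, $G$ is APF if and only if $\sum_nc_n=\infty$.
\end{lemma}

\begin{proof}
By simplicity, the conjugates of any $x\in\fg\setminus p\fg$ span an open submodule of $\fg$. By compactness and Nakayama's lemma, all these submodules contain $p^{b_0}\fg$ for a fixed $b_0$. Let $n>b_0$, and consider the open normal subgroup $N\coloneqq G[i(g)]$. For $m\ge n$ it contains $g^{p^{m-n}}\in G_m\setminus G_{m+1}$, so \eqref{eq:log} gives $G_{m+b_0}\subset NG_{2m}\subset NG_{m+b_0+1}$. It follows that $G_{n+b_0}\subset N$, \emph{i.e.}, $i(g)\le a_{n+b_0}$. For $n\le b_0$ we apply this to a power of $g$. Thus $b=2b_0+1$ works. The last assertion follows by integrating over $G$.
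\end{proof}

Since $G_n\subset G[a_n]$, we have $\kappa(G)\ge\limsup_nc_n$. For the rest of this section we therefore assume that $\sum_nc_n=\infty$ and $c_n\to0$, and we seek a contradiction. Put $e_n\coloneqq\max_{r\ge n}c_r$ and $C_0\coloneqq p^{db}$.

Let $\lambda\colon G\to\Z_p$ be the logarithm followed by a surjective linear form on $\fg$. By \eqref{eq:log}, for $n\le r\le2n$ it induces a surjective homomorphism $G_r\to p^r\Z/p^{2n}\Z$, whose fibers have measure $p^{-dr+r-2n}$. For $n\le m<2n$ put
\[ S(n,m)\coloneqq\{g\in G_n:v_p(\lambda(g))=m\},\qquad J(n,m)\coloneqq\int_{S(n,m)}i\,d\mu .\]
The set $S(n,m)$ does not meet $G_{m+1}$. For $n\le r\le m$, it meets $G_r$ in a set of measure $(1-1/p)p^{-dr+r-m}$. So Lemma~\ref{l:compare} gives
\begin{gather}
c_m/2\le J(n,m)\le2C_0e_n,\label{eq:J1}\\
J(n-1,m)\le J(n,m)+C_0p^{n-1-m}c_{n-1+b}\qquad\text{for }n\le m<2n-2.\label{eq:J2}
\end{gather}
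Put $m_n\coloneqq\lfloor3n/2\rfloor$, and call $n$ \emph{good} if $e_n\le p^{n/4}e_{2n}$.

\begin{lemma}\label{l:monotone}
If $n$ is good and sufficiently large, then $J(n,m)\le J(n,m+1)$ for $n\le m<m_n$.
\end{lemma}

\begin{proof}
Let $H'$ be the kernel of $\lambda\colon G_n\to p^n\Z/p^{2n}\Z$, and put
\[ l\coloneqq a_{m+b+1}+1,\qquad H\coloneqq H'\cap G[l],\qquad E\coloneqq\frac{e_{2n}}{2\mu(H)} .\]
Then $H$ is normal in $G_n$, and $G_{m+b+2}\subset G[l]\subset G_{m+2}$ by Lemma~\ref{l:compare}. For large $n$ we have $m+b+2\le2n$, so $G_{2n}\subset H$. Choose $r\ge2n$ with $c_r=e_{2n}$. By \eqref{eq:norm}, some $\eps_j(H)$ is at least $a_r/[H:G_r]=2E$. Lemma~\ref{l:transfer} therefore gives a homomorphism $G_n/H\to\cN/\cN[E]$ that preserves $\min\{i,E\}$ outside $G[l]$. Let $B$ be the image of $H'$.

For every $\sigma\in G_n$, since $n$ is good and large,
\[ \int_{\sigma H'\setminus G[l]}i\,d\mu\le C_0e_n\sum_{s=n}^{m+b+1}p^{s-2n}\le2C_0p^{b-n/4}e_{2n}<\frac{\mu(H)E}{p+1}.\]
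Outside $G[l]$ the function $i$ is constant on cosets of $H$. So its sum over the cosets of $H$ in $\sigma H'\setminus G[l]$ is less than $E/(p+1)$. In particular, all these values of $i$ are preserved by the homomorphism. Taking $\sigma=1$ shows that $B\cong H'/H$, and that $D<E/(p+1)$ in the notation of Lemma~\ref{l:delta}. If $\sigma$ lies in $S(n,m)$ or in $S(n,m+1)$, then $\sigma H'$ does not meet $G[l]$. Hence $\bar\sigma\notin B$ and
\[ I(\bar\sigma)=\frac1{\mu(H)}\int_{\sigma H'}i\,d\mu<\frac{E}{p+1}.\]
For $\sigma\in S(n,m)$, Lemma~\ref{l:delta} now gives $\int_{\sigma^pH'}i\,d\mu\ge p\int_{\sigma H'}i\,d\mu$. The $p$th power map is $p$-to-one from the cosets of $H'$ in $S(n,m)$ onto those in $S(n,m+1)$. Summing over the former proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:simple}]
Put $y_n\coloneqq J(n,m_n)>0$. If $n$ is good and large, then Lemma~\ref{l:monotone} and \eqref{eq:J1} give
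\begin{equation}\label{eq:cy}
c_m\le2y_n\qquad\text{for }n\le m\le m_n .
\end{equation}
Combining this with \eqref{eq:J2} and Lemma~\ref{l:monotone}, we get
\[ y_{n-1}\le\bigl(1+2C_0p^{-\lfloor(n-1)/2\rfloor}\bigr)y_n .\]
Fix $n_0$ so large that these statements hold for all good $n\ge n_0$, that the product of the above factors over all $n\ge n_0$ is at most $2$, and that $p^{n_0/4}\ge8C_0p^d$. Then
\begin{equation}\label{eq:yy}
y_r\le2y_s\qquad\text{if }n_0\le r\le s\text{ and }r+1,\dots,s\text{ are good}.
\end{equation}

We claim that every $n\ge n_0$ is good. The sequence $e_n$ is nonincreasing and has infinite sum, so there are arbitrarily large $n_1$ with $e_{2n_1}\ge n_1^{-2}$. Take one with $p^{n_1/8}\ge e_0n_1^2$. Then every $n$ with $n_1/2\le n\le n_1$ is good. We continue by descending induction. Let $n_0\le n<n_1/2$, and suppose that $n+1,\dots,n_1$ are good. By \eqref{eq:cy}, \eqref{eq:yy} and \eqref{eq:J1},
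\[ c_r\le2y_r\le4y_{2n}\le8C_0e_{2n}\qquad\text{for }n<r\le2n .\]
Also $c_n\le p^dc_{n+1}$. Hence $e_n\le8C_0p^de_{2n}$, and $n$ is good. This proves the claim.

Now \eqref{eq:yy} and \eqref{eq:J1} give $0<y_{n_0}\le4C_0e_n$ for all $n\ge n_0$, which contradicts $c_n\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:lie} and of the applications}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:lie}]
Let $G$ be APF. We show that it is of Galois type by induction on its dimension $d\ge1$. Every closed subgroup $N$ of $G$ is APF, since $\varphi_N\ge\varphi_G$. By Lemma~\ref{l:open} we may thus assume that $G\subset\cN$ is uniform. If $d=1$, then $G\cong\Z_p$ and (N5) applies. If the Lie algebra is simple, we apply Propositions~\ref{p:simple} and~\ref{p:kappa}.

Otherwise the Lie algebra has a nonzero proper ideal, so $G$ has a closed normal subgroup $N$ with $0<\dim N<d$ \cite[4.31]{DDMS}. By induction, $N$ comes from an extension $L/K$. If $K$ had characteristic zero, Lemma~\ref{l:normalizer} would embed the infinite group $G/N$ in the finite group $\Aut(K)$. So $K$ has characteristic $p$, and $\eps(N)=\infty$ by Proposition~\ref{p:charp}. The group $Q\cong G/N$ of Lemma~\ref{l:up} is then APF. It is of Galois type by induction, and hence so is $G$.
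\end{proof}

\begin{proof}[Proof of Corollary \ref{c:simple}]
Replacing $G$ by an open subgroup, and $g$ and $h$ by $p$-power iterates, we may assume that $G$ is uniform. If $g\in G_s\setminus G_{s+1}$, then $a_{n+s}\le i_n(g)\le a_{n+s+b}$ by Lemma~\ref{l:compare}. So the series diverges if and only if $G$ is APF, and the first assertion follows from Theorem~\ref{thm:lie}. For $l=a_{n+b}+1$ we have $G[l]\subset G_{n+1}$. Condition (3) of Theorem~\ref{thm:lie} therefore gives $\inf_nc_n>0$. Since $i_n(h)\ge a_n$, the second assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:swan}]
By Theorem~\ref{thm:lie}, $G$ comes from an extension $L/K$. The representation factors through $G/G[l]$ for some $l$, and by (N1) the integral is its Swan conductor as a representation of $\Gal(L^{G[l]}/K)$. This is an integer by Artin's theorem \cite[VI, \S2]{Ser79}.
\end{proof}

\end{document}
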